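# Finite subsets of the projective plane in positive characteristic: the sharp weak Dirac bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-collinear set of $N$ points of the complex projective plane has a point lying on at least $N/3+1$ of the lines it spans, and this bound is optimal. We prove the same bound over every field of characteristic $p\ge 2N/3$. To do so we study the vector fields tangent to order two to the dual arrangement, through their leading parts along its lines. We deduce the Sylvester–Gallai theorem for non-coplanar sets of at most $3p$ points. We also obtain a sharp inequality of Beck type, which extends Blokhuis's theorem on blocking sets, and a version of the Hirzebruch–Langer inequality in characteristic $p$.

*Keywords:* spanned line, line arrangement, foliation, positive characteristic.

## Introduction

Let $K$ be a field of characteristic $p$, with the convention $p=\infty$ in characteristic zero, and let $\mathcal P$ be a set of $N\ge3$ points of $\mathbb P^2_K$. A line $L$ is *spanned* by $\mathcal P$ if the number $|L|$ of points of $\mathcal P$ on it is at least $2$. The *degree* of a point of $\mathcal P$ is the number of spanned lines through it. G. Dirac [Di51] conjectured that a non-collinear real set has a point of degree about $N/2$ or more. The *weak Dirac problem* asks for a point of degree at least $cN$. Over $\mathbb R$, the existence of such a constant $c>0$ is due to J. Beck [Bec83] and to E. Szemerédi and W. Trotter [ST83].

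Z. Han [Ha17] reached the bound $N/3+1$ by means of A. Langer's refinement [La03] of an inequality of F. Hirzebruch [Hi83]. This bound is valid and optimal over $\mathbb C$, *see* [dZ18]. M. de Borbon and D. Panov [dBP24] extended the inequality to higher dimension. M. Kroeker and B. Lund [KL26] recently found the optimal degree bound in every complex dimension. All these proofs rest on Hodge theory or on Hermitian positivity.

In characteristic $p$ the size of $\mathcal P$ must be restricted, as the plane $\mathbb P^2(\mathbb F_p)$ shows. Inequalities of Hirzebruch type are known for configurations which lift modulo $p^2$ [La16]. For general sets, S. Stevens and F. de Zeeuw [SdZ17] proved incidence bounds weaker than that of Szemerédi and Trotter. A bound of the optimal order has been announced by M. Lewko [Le26]; we cite this preprint from memory and do not use it. Beck's argument turns such a bound into some constant $c>0$, but it has not produced $1/3$ even over $\mathbb R$.

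We determine the optimal constant, in a range linear in $p$.

**Theorem A** (Theorem 4.1). *Every non-collinear set of $N$ points of $\mathbb P^2_K$ has a point of degree at least $\min(N/3,\,p/2)+1$. In particular, if $N\le 3p/2$, it has a point of degree at least $\lceil N/3\rceil+1$.*

Over an algebraically closed field this bound is attained for every $N\le 3p/2$, and it fails for $N=3p+1$ (Examples 1.1 and 1.2). The constant is thus the best possible, and so is the range up to a factor $2$.

L. M. Kelly [Ke86], answering a question of J.-P. Serre, showed that a finite non-coplanar subset of $\mathbb P^3_{\mathbb C}$ spans a line with exactly two points. Theorem A allows us to carry his argument over to characteristic $p$.

**Corollary B** (Corollary 4.5). *Every non-coplanar set of at most $3p$ points of $\mathbb P^3_K$ spans a line containing exactly two of its points.*

We then turn to the set of all spanned lines.

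**Theorem C** (Theorem 5.1). *Assume that $N\le 3p$ and that no line contains more than $2N/3$ points of $\mathcal P$. Then*
$$\sum_{L\text{ spanned}}(|L|-1)\ \ge\ \tfrac29N^2+\tfrac23N-1 .$$
*In particular $\mathcal P$ spans at least $\frac4{63}N^2$ lines.*

Here both the displayed inequality and the range $N\le3p$ are optimal. A. Blokhuis [Bl94] proved that a subset of $\mathbb P^2(\mathbb F_p)$ which meets every line and contains none has at least $3(p+1)/2$ points. T. Szőnyi and Zs. Weiner [SW12] studied the stability of this theorem. We obtain a quantitative form, which is sharp when $N=3n$ and $n-1$ divides $p-1$.

**Corollary D** (Corollary 5.2). *A set of $N\le 3p$ points of $\mathbb P^2(\mathbb F_p)$, at most $2N/3$ of them collinear, is disjoint from at least $(p-\frac N3)(p+1-\frac{2N}3)$ lines of $\mathbb P^2(\mathbb F_p)$.*

For Langer's inequality itself, our result has an error term.

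**Theorem E** (Theorem 5.3). *If no line contains more than $2N/3$ points of $\mathcal P$, then*
$$\sum_{L\text{ spanned}}|L|\ \ge\ \frac{N^2}3+N-\frac{4N^4}{p^2}.$$
*The last term can be omitted when $p\ge4N^2$.*

Our starting point is an idea from S. Bedrouni's thesis [Bed17, Propositions 2.2 and 3.9]. A foliation degenerates along an invariant line to a homogeneous foliation, that is, to a rational self-map of $\mathbb P^1$, and its radial singularities become fixed critical points of this map. Counting such points requires no positivity and remains valid in degree less than $p$. We use this first for foliations, and then adapt it to vector fields tangent to order two to an arrangement.

The modules formed by these fields go back to G. Ziegler [Zi89], and to L. Solomon and H. Terao [SoT98]. Deriving incidence inequalities from Bogomolov's inequality is the strategy of [dBP24], where parabolic bundles over $\mathbb C$ are used. Over $\mathbb C$, Theorem C follows from [dPW99] and from the bound $3d$ for the number of invariant lines of a foliation [Pe01]; *see* [MSS26] for a related use of this bound.

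**Organization of the paper.** Section 1 fixes the notation and recalls the facts we need on vector bundles. In Section 2 we bound the number of invariant lines of a foliation. In Section 3 we compute the Chern classes of the bundles attached to an arrangement. Theorem A and Corollary B are proved in Section 4, and the other statements in Section 5.

## 1. Preliminaries

Extending $K$ does not change incidences, so we take $K$ algebraically closed.

### 1.1. Line arrangements

By duality, $\mathcal P$ becomes an *arrangement* $\mathcal A$ of $N$ lines $H=\{\ell_H=0\}$. We put $Q=\prod_H\ell_H$. A *vertex* is a point $s$ lying on $k_s\ge2$ lines of $\mathcal A$, and $n_H$ is the number of vertices on $H$. Vertices correspond to spanned lines, and the $n_H$ are the degrees. Counting pairs of lines gives
$$\sum_{s\in H}(k_s-1)=N-1,\qquad \sum_s k_s(k_s-1)=N(N-1),\qquad \sum_sk_s=\sum_Hn_H. \tag{1.1}$$

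**Example 1.1.** Let $n\ge2$, with $n-1\ne0$ in $K$. The invariant lines of the Fermat foliation of degree $n$ form the arrangement
$$xyz\,(x^{n-1}-y^{n-1})(y^{n-1}-z^{n-1})(z^{n-1}-x^{n-1})=0 .$$
It has $N=3n$ lines. Its vertices are $3(n-1)$ double points, $(n-1)^2$ triple points and three further points of multiplicity $n+1$. Hence $n_H=n+1$ for all $H$, and $\sum(k_s-1)=2n^2+2n-1$. These are the values $N/3+1$ and $\frac29N^2+\frac23N-1$. Deleting one or two lines shows that the bound $\lceil N/3\rceil+1$ cannot be improved for the other values of $N$.

**Example 1.2.** Let $p<\infty$, and let $\mathcal P$ consist of the $3p+1$ points of three concurrent lines of $\mathbb P^2(\mathbb F_p)$. Every degree is at most $p+1<N/3+1$. Moreover $\sum(|L|-1)=2p^2+3p$, which is less than $\frac29N^2+\frac23N-1$.

### 1.2. Foliations

Let $\mathrm R=x\partial_x+y\partial_y+z\partial_z$. A *foliation of degree* $d\ge0$ is given by a $1$-form $\omega$ with $\omega(\mathrm R)=0$, whose coefficients are coprime homogeneous polynomials of degree $d+1$. The line $\{\ell=0\}$ is *invariant* if $\ell$ divides $\omega\wedge\mathrm d\ell$. If $d=0$, then $\omega=x\,\mathrm dy-y\,\mathrm dx$ in suitable coordinates, and the invariant lines are concurrent.

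### 1.3. Vector bundles on the plane

Let $\mathcal E$ be a vector bundle of rank $\rho$ on $\mathbb P^2_K$. List the slopes of the quotients of its Harder–Narasimhan filtration as $-a_1\ge\dots\ge-a_\rho$, each repeated according to the rank of the quotient. We call $(a_1,\dots,a_\rho)$ the *type* of $\mathcal E$. Then $\sum a_i=-c_1(\mathcal E)$, and:

- if $a_1<a_2$, the first step of the filtration is $\mathcal O(-a_1)$, so $\mathcal E(a_1)$ has a non-zero section;
- if $a_{\rho-1}<a_\rho$, the last quotient has rank one, so there is a non-zero morphism $\mathcal E\to\mathcal O(-a_\rho)$.

Bogomolov's inequality holds on the plane in every characteristic. We recall the classical argument.

**Lemma 1.3.** *We have $c_2(\mathcal E)\ge\sum_{i<j}a_ia_j$.*

*Proof.* Let $\mathcal G$ be a slope-stable bundle of rank $r$. Then $h^0(\mathcal End\,\mathcal G)=1$, and $h^2(\mathcal End\,\mathcal G)=\dim\operatorname{Hom}(\mathcal G,\mathcal G(-3))=0$. By Riemann–Roch,
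$$r^2+2r\operatorname{ch}_2(\mathcal G)-c_1(\mathcal G)^2=\chi(\mathcal End\,\mathcal G)\le1 .$$
Hence $\operatorname{ch}_2(\mathcal G)\le c_1(\mathcal G)^2/2r$. This also holds for a slope-stable torsion-free sheaf, since passing to the bidual does not decrease $\operatorname{ch}_2$. Refining the Harder–Narasimhan filtration into one with stable quotients, we get $\operatorname{ch}_2(\mathcal E)\le\frac12\sum a_i^2$. The lemma follows from $c_2=\frac12c_1^2-\operatorname{ch}_2$. ∎

## 2. Invariant lines of a foliation of degree less than $p$

Over $\mathbb C$ the following bound is classical [Pe01].

**Proposition 2.1.** *A foliation of degree $d$, with $1\le d<p$, has at most $3d$ invariant lines.*

The proof uses the homogeneous degeneration. Let $\mathcal A$ be an arrangement of $N$ invariant lines, and let $H=\{z=0\}$ be one of them. Then
$$\omega=zA\,\mathrm dx+zB\,\mathrm dy-(xA+yB)\,\mathrm dz,$$
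with $A$ and $B$ of degree $d$. Let $A_0,B_0$ be their restrictions to $z=0$. The homotheties of the chart $z=1$ make $\omega$ degenerate to $A_0\,\mathrm dx+B_0\,\mathrm dy$. As in [Bed17], we consider
$$C=xA_0+yB_0,\qquad D=\partial_xA_0\,\partial_yB_0-\partial_yA_0\,\partial_xB_0 .$$
Note that $C\ne0$, since $z$ does not divide $\omega$. For a vertex $s=[u:v:0]$, put $\lambda_s=vx-uy$.

**Lemma 2.2.** *The forms $uA_0+vB_0$, $C$ and $D$ are divisible by $\lambda_s^{k_s-1}$, $\lambda_s$ and $\lambda_s^{k_s-2}$ respectively.*

*Proof.* The $k_s-1$ lines through $s$ other than $H$ have equations $\lambda_s-cz=0$. In the chart $z=1$ we have $\omega\wedge\mathrm d\lambda_s=-(uA+vB)\,\mathrm dx\wedge\mathrm dy$, so each of these equations divides $uA+vB$. Setting $z=0$ gives the first assertion, and hence $C(u,v)=0$. Finally, up to a non-zero constant, $D$ is the Jacobian determinant of $uA_0+vB_0$ and one of $A_0$, $B_0$. ∎

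*Proof of Proposition 2.1.* We first check that $k_s\le d+1$ for every vertex. Take coordinates with $s=[0:0:1]$. Each invariant line through $s$ divides the coefficient of $\mathrm dz$ in $\omega$. This coefficient is not zero, for otherwise $\omega$ would be a multiple of $x\,\mathrm dy-y\,\mathrm dx$ and $d$ would be $0$.

Now return to the line $H$. Since $C\ne0$, Lemma 2.2 gives $n_H\le d+1$.

If $D\neq0$, the same lemma gives
$$N-1-n_H=\sum_{s\in H}(k_s-2)\le 2d-2,$$
so $N\le3d$.

If $D=0$, we use the identity $xD=d\,(A_0\partial_yB_0-B_0\partial_yA_0)$. A rational function of degree less than $p$ with zero derivative is constant. Thus $u_0A_0+v_0B_0=0$ for a unique point $s_0=[u_0:v_0:0]$. For the vertices $s\neq s_0$ of $H$, the forms $uA_0+vB_0$ are non-zero multiples of a single form of degree $d$. By Lemma 2.2, the sum of $k_s-1$ over these vertices is at most $d$. At most $d$ further lines meet $H$ at $s_0$. Therefore $N\le2d+1\le3d$. ∎

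**Corollary 2.3.** *Let $\mathcal A$ be an arrangement of $N\le3p$ lines, at most $2N/3$ of them concurrent. Let $\alpha\ne0$ be a $1$-form with homogeneous rational coefficients of degree $-b$, regular outside $\mathcal A$. Assume that $\alpha(\mathrm R)=0$ and that, for every $H\in\mathcal A$, the form $\alpha\wedge\mathrm d\ell_H$ has no pole along $H$. Then $b\le 2N/3-1$.*

*Proof.* Along $H=\{z=0\}$ the coefficients of $\mathrm dx$ and $\mathrm dy$ are regular. Since $\alpha(\mathrm R)=0$, that of $\mathrm dz$ has at most a simple pole. Thus $Q\alpha$ has polynomial coefficients of degree $r+1$, where $r=N-1-b$.

Suppose that $r<N/3$. Write $Q\alpha=h\omega$, where $\omega$ defines a foliation of degree $d\le r<p$ and $\deg h=r-d$. The lines of $\mathcal A$ which do not divide $h$ are invariant, and there are at least $N-r+d$ of them. If $d=0$, more than $2N/3$ lines are concurrent. If $d\ge1$, Proposition 2.1 gives $N\le r+2d\le 3r<N$. Both conclusions are impossible. ∎

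## 3. Bundles of vector fields tangent to an arrangement

For $m\ge1$, define sheaves $\mathcal E_m$ and $\mathcal T$ by the exact sequence
$$0\to\mathcal E_m\to\mathcal O\partial_x\oplus\mathcal O\partial_y\oplus\mathcal O\partial_z\to\bigoplus_{H\in\mathcal A}\mathcal O_{mH}\to\mathcal T\to0, \tag{3.1}$$
where the middle map is $\xi\mapsto(\xi(\ell_H))_H$. A section of $\mathcal E_m(a)$ is a vector field $\xi$ with homogeneous coefficients of degree $a$ such that $\ell_H^m$ divides $\xi(\ell_H)$ for every $H$.

Near a point of $H=\{z=0\}$ which is not a vertex, $\mathcal T$ vanishes and $\mathcal E_m$ has the basis $\partial_x,\partial_y,z^m\partial_z$. Consequently, a morphism $\mathcal E_m\to\mathcal O(-b)$ is a $1$-form $\alpha$ with coefficients of degree $-b$, regular outside $\mathcal A$, such that $\alpha\wedge\mathrm d\ell_H$ has no pole along $H$.

Near a vertex $s=[0:0:1]$, only the lines through $s$ matter. Let $M_s$ be the graded $K[x,y]$-module of fields $\xi=f\partial_x+g\partial_y$ such that $\ell_H^m$ divides $\xi(\ell_H)$ for all $H\ni s$. It is isomorphic to the kernel of a graded map between free modules, so it is free by Hilbert's syzygy theorem. Let $\xi_1,\xi_2$ be a homogeneous basis, of degrees $e_1(s)\le e_2(s)$. Then
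$$\partial_z,\ \xi_1,\ \xi_2\quad\text{is a basis of $\mathcal E_m$ near $s$.} \tag{3.2}$$
So $\mathcal E_m$ is a vector bundle of rank $3$. The next proposition is known in characteristic zero [Zi89, ATW07, WY07]. We prove it in order to keep track of $p$.

**Proposition 3.1.**

1. *We have $e_1(s)+e_2(s)=mk_s$, $\;c_1(\mathcal E_m)=-mN$ and $c_2(\mathcal E_m)=\sum_se_1(s)e_2(s)$.*
2. *If $m=1$, then $e_1(s)=1$ and $e_2(s)=k_s-1$.*
3. *If $m=2$ and $k_s\le p$, then $e_1(s)=e_2(s)=k_s$.*

*Proof.* **1.** The stalk $\mathcal T_s$ is the cokernel of $K[x,y]^2\to\bigoplus_{H\ni s}K[x,y]/(\ell_H^m)$. It has finite length, and its Hilbert series is
$$\frac{k_s(1-t^m)-2+t^{e_1}+t^{e_2}}{(1-t)^2}.$$
The numerator vanishes to order two at $t=1$, whence $e_1+e_2=mk_s$. The length is then $\frac12(e_1^2+e_2^2-m^2k_s)$. From (3.1) we get $c_1=-mN$ and
$$\operatorname{ch}_2(\mathcal E_m)=\tfrac12m^2N+\tfrac12\sum_s(e_1^2+e_2^2-m^2k_s).$$
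By (1.1), $c_2=\frac12c_1^2-\operatorname{ch}_2=\frac12\sum_s(m^2k_s^2-e_1^2-e_2^2)=\sum_se_1e_2$.

**2.** The module $M_s$ contains $\mathrm R_s=x\partial_x+y\partial_y$ and no non-zero constant field.

**3.** Let $\xi\in M_s$ be homogeneous of degree $a$, with $0<a<k_s$. Differentiating its coefficients gives fields $\partial_x\xi$ and $\partial_y\xi$, which are tangent to the $k_s$ lines. Their determinants with $\mathrm R_s$ have degree $a$ and vanish on these lines, so they are zero. Thus $\partial_x\xi=f\mathrm R_s$ and $\partial_y\xi=g\mathrm R_s$.

The equality of the mixed derivatives shows that $f\partial_y-g\partial_x$ is a multiple of $\mathrm R_s$, that is, $xf+yg=0$. By Euler's identity, $a\xi=(xf+yg)\mathrm R_s=0$. As $0<a<p$, we get $\xi=0$. Hence $e_1\ge k_s$, and we conclude by assertion 1. ∎

**Corollary 3.2.** *If $\mathcal E_m$ has type $(a_1,a_2,a_3)$, then*
$$\frac{m^2}4\sum_{H}\Big(\frac N3+1-n_H\Big)\ \le\ \frac12\sum_{i=1}^3\Big(a_i-\frac{mN}3\Big)^2 .$$

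*Proof.* By Proposition 3.1 and (1.1),
$$c_2(\mathcal E_m)\le\frac{m^2}4\sum_s k_s^2=\frac{m^2}4\Big(N^2-N+\sum_H n_H\Big).$$
By Lemma 1.3, $c_2(\mathcal E_m)\ge\frac13m^2N^2-\frac12\sum(a_i-mN/3)^2$. ∎

## 4. Arrangements having few vertices on each line

This section is devoted to the following statement.

**Theorem 4.1.** *Let $n\ge1$ be an integer with $2n<p$. If the lines of $\mathcal A$ are not all concurrent and each carries at most $n+1$ vertices, then $N\le3n$.*

Theorem A follows by taking for $n+1$ the largest degree: either $n\ge p/2$ or $n\ge N/3$.

The proof rests on two lemmas. The first shows that a line subsheaf of $\mathcal E_2$ of large degree forces a line with many vertices. The second shows that a rank one quotient of small degree forces many lines with few vertices.

**Lemma 4.2.** *Assume that the lines of $\mathcal A$ are not all concurrent and that $k_s\le p$ for all $s$. If $\mathcal E_2(a)$ has a non-zero section for some $a<p$, then $n_H\ge N+1-a$ for some $H$.*

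*Proof.* We may take $a$ minimal. Let $\xi$ be a non-zero section, and suppose that $n_H\le N-a$ for all $H$. Write $\xi(\ell_H)=\ell_H^2\,g_H$, with $g_H$ of degree $a-2$.

By (3.2) and Proposition 3.1(3), the polynomial $\xi(\ell_H)$ vanishes to order at least $k_s$ at each vertex $s\in H$. The leading part $g_H|_H$ therefore vanishes there to order at least $k_s-2$. Now
$$\sum_{s\in H}(k_s-2)=N-1-n_H>a-2 .$$
Hence $g_H|_H=0$. In other words, $\ell_H^3$ divides $\xi(\ell_H)$ for every $H$.

It follows that $\partial_x\xi$, $\partial_y\xi$ and $\partial_z\xi$ are sections of $\mathcal E_2(a-1)$. They vanish by minimality, so $a\xi=0$ by Euler's identity. Since $a<p$, this forces $a=0$. Then $\xi$ is a non-zero constant vector with $\xi(\ell_H)=0$ for all $H$, and the lines are concurrent, a contradiction. ∎

**Lemma 4.3.** *Assume that $N\le3p$ and that $k_s\le\min(p,2N/3)$ for all $s$. If there is a non-zero morphism $\alpha:\mathcal E_2\to\mathcal O(-b)$ with $b>2N/3$, then $n_H\le N+1-b$ for at least $b-1$ lines $H$.*

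*Proof.* The field $Q\,\mathrm R$ is a section of $\mathcal E_2(N+1)$. So $P=\alpha(Q\,\mathrm R)$ is a homogeneous polynomial of degree $N+1-b$. By Corollary 2.3 we have $\alpha(\mathrm R)\neq0$, so $P\ne0$.

Let $s=[0:0:1]$ be a vertex. The $\partial_z$-component of $Q\,\mathrm R$ vanishes at $s$. Its remaining part $Q\,(x\partial_x+y\partial_y)$ vanishes to order $k_s+1$, whereas $\xi_1$ and $\xi_2$ are homogeneous of degree $k_s$ and linearly independent. Hence the three coordinates of $Q\,\mathrm R$ in the basis (3.2) vanish at $s$, and $P(s)=0$.

Thus the curve $\{P=0\}$ contains every vertex. At least $N-\deg P=b-1$ lines of $\mathcal A$ are not components of this curve, and each of them carries at most $\deg P$ vertices. ∎

*Proof of Theorem 4.1.* Suppose that $N>3n$. Deleting lines while keeping three non-concurrent ones, we may assume that $N=3n+1$. Then
$$\delta_H:=\tfrac N3+1-n_H>0\qquad\text{for every }H .$$
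A line of $\mathcal A$ which misses the vertex $s$ carries at least $k_s$ vertices. So $k_s\le n+1\le\min(p,2N/3)$. Since also $N\le3p$, both lemmas apply.

Let $(a_1,a_2,a_3)$ be the type of $\mathcal E_2$. Corollary 3.2 reads
$$\sum_H\delta_H\le\frac12\sum_{i}\Big(a_i-\frac{2N}3\Big)^2. \tag{4.1}$$
The left side is positive, so $a_1<2N/3<a_3$.

*First case: $a_1<a_2$.* Then $a_1$ is an integer and $\mathcal E_2(a_1)$ has a non-zero section. As $a_1\le2n<p$, Lemma 4.2 provides a line with $n_H\ge N+1-2n=n+2$. This contradicts the hypothesis.

*Second case: $a_1=a_2$.* Put $b=a_3$ and $\sigma=b-2N/3>0$. There is a non-zero morphism $\mathcal E_2\to\mathcal O(-b)$, and the right side of (4.1) equals $\frac34\sigma^2$. By Lemma 4.3, we have $\delta_H\ge\sigma$ for at least $b-1$ lines. The other $\delta_H$ are positive, so
$$(b-1)\,\sigma\le\tfrac34\sigma^2 .$$
This is impossible, because $b-1=\sigma+2N/3-1>\sigma$. ∎

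**Remark 4.4.** If $\mathcal A$ is defined over $\mathbb F_p$, then $x^p\partial_x+y^p\partial_y+z^p\partial_z$ is a section of $\mathcal E_2(p)$ whose derivatives vanish. This is why the argument stops at $2n<p$.

**Corollary 4.5.** *A non-coplanar set $\mathcal P$ of $N\le3p$ points of $\mathbb P^3_K$ spans a line containing exactly two of its points.*

*Proof.* We follow [Ke86]. Suppose that every spanned line has at least three points. Projection from a point $O\in\mathcal P$ gives a non-collinear planar set of $N'\le(N-1)/2<3p/2$ points. By Theorem A, one of these has degree at least $N'/3+1$. Hence some line spanned by the projected set has at most three points.

This line comes from a plane $\Pi$ such that $\mathcal P\cap\Pi$ lies on exactly two or three spanned lines through $O$. If there are two, joining a point other than $O$ on each of them gives a line with two points. So there are three.

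In suitable coordinates on $\Pi$, the points other than $O=[0:0:1]$ are $[0:1:u]$, $[1:0:v]$ and $[1:1:w]$. Here $u,v,w$ run over finite sets $U,V,W\subset K$, each with at least two elements. Three such points are collinear exactly when $w=u+v$. Therefore $U+V\subset W$ and $W-V\subset U$, so $U$ is invariant under a non-zero translation. This forces $p<\infty$ and $|U|\ge p$. The same holds for $V$, and $|W|\ge|U|$. Thus $N\ge3p+1$, a contradiction. ∎

## 5. Inequalities for the multiplicities of the vertices

In this section $N\ge3$, and at most $2N/3$ lines of $\mathcal A$ are concurrent.

### 5.1. The case $m=1$

**Theorem 5.1.** *If $N\le3p$, then $\beta:=\sum_s(k_s-1)\ge\frac29N^2+\frac23N-1$, and $\mathcal A$ has at least $\frac4{63}N^2$ vertices.*

*Proof.* The section $\mathrm R$ of $\mathcal E_1(1)$ vanishes nowhere, so $\mathcal G=\mathcal E_1/\mathcal O(-1)\mathrm R$ is a bundle of rank $2$. By Proposition 3.1,
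$$c_1(\mathcal G)=1-N,\qquad c_2(\mathcal G)=\beta-N+1 .$$
Let $(a_1,a_2)$ be its type. If $a_1=a_2$, then $a_1=(N-1)/2\ge N/3$. If $a_1<a_2$, there is a non-zero morphism $\mathcal E_1\to\mathcal O(-a_2)$ which kills $\mathrm R$. Corollary 2.3 gives $a_2\le 2N/3-1$, so again $a_1\ge N/3$. By Lemma 1.3,
$$\beta-N+1\ \ge\ a_1(N-1-a_1)\ \ge\ \frac N3\Big(\frac{2N}3-1\Big), \tag{5.1}$$
which is the first assertion.

In particular $\beta\ge\frac29N^2$, and $\sum(k_s-1)^2=N(N-1)-\beta\le\frac79N^2$. By the Cauchy–Schwarz inequality, there are at least $\beta^2/\sum(k_s-1)^2\ge\frac4{63}N^2$ vertices. ∎

**Corollary 5.2.** *If $\mathcal A$ is defined over $\mathbb F_p$ and $N\le3p$, then at least $(p-\frac N3)(p+1-\frac{2N}3)$ points of $\mathbb P^2(\mathbb F_p)$ lie on no line of $\mathcal A$.*

*Proof.* The lines cover $N(p+1)-\beta$ rational points. This leaves $p^2-(N-1)p+(\beta-N+1)$ points, and we apply (5.1). ∎

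### 5.2. The case of large $m$

**Theorem 5.3.** *The number $\delta=\frac{N^2}3+N-\sum_sk_s$ is at most $4N^4/p^2$. If $p\ge4N^2$, then $\delta\le0$.*

The proof uses the following lemma.

**Lemma 5.4.** *If $2mN\le3p$, the type of $\mathcal E_m$ satisfies $a_{i+1}-a_i\le N$ for $i=1,2$.*

*Proof.* Otherwise, let $\mathcal W$ be the step of rank $i$ of the Harder–Narasimhan filtration. It satisfies
$$-c_1(\mathcal W)<imN/3\le p. \tag{5.2}$$
The operator $\xi\mapsto Q\,\partial_x\xi$ sends $\mathcal E_m$ to $\mathcal E_m(N-1)$. It induces an $\mathcal O$-linear map $\mathcal W\to(\mathcal E_m/\mathcal W)(N-1)$. This map is zero, since every slope of the source exceeds every slope of the target. The same holds for $\partial_y$ and $\partial_z$. So the subspace $W\subset K(x,y,z)^3$ spanned by $\mathcal W$ is stable under differentiation.

The line $\Lambda^iW$ is spanned by a vector $w$ whose coordinates are coprime forms of degree $e\le-c_1(\mathcal W)<p$. Each partial derivative of $w$ is a polynomial multiple of $w$, hence is zero. Euler's identity then gives $e=0$. Thus $\mathcal W=\mathcal E_m\cap(\mathcal O\otimes U)$ for a subspace $U\subset K^3$ of dimension $i$.

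It follows that $-c_1(\mathcal W)$ is $m$ times the number of lines $H$ with $\ell_H|_U\ne0$. This number is at least $N/3$ if $i=1$, and at least $N-1\ge2N/3$ if $i=2$. This contradicts (5.2). ∎

*Proof of Theorem 5.3.* By (1.1), $\delta=\sum_H(N/3+1-n_H)$. If $2mN\le3p$, Corollary 3.2 and Lemma 5.4 give
$$\frac{m^2}4\,\delta\ \le\ \frac16\sum_{i<j}(a_i-a_j)^2\ \le\ N^2 .$$
If $p=\infty$, let $m$ tend to infinity. If $2N\le p<\infty$, take $m=\lceil p/N\rceil$. If $p<2N$, then $4N^4/p^2>N^2\ge\delta$. This proves the first assertion. When $p\ge4N^2$ we obtain $\delta\le1/4$, and $3\delta$ is an integer. ∎

We have not been able to remove the error term in a range linear in $p$.

**Problem 1.** *Is there a constant $c>0$ such that $\delta\le0$ whenever $N\le cp$?*

**Problem 2.** *What is the largest constant $\gamma$ such that the bound $N/3+1$ of Theorem A holds for all $N\le\gamma p$ when $p$ is large?* Theorem A and Example 1.2 give $3/2\le\gamma\le3$.
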